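# Soliton resolution for the Boussinesq equation, uniformly in space and without genericity assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a global Schwartz solution of the Boussinesq equation $u_{tt}=u_{xx}+(u^2)_{xx}+u_{xxxx}$ resolves into solitons and breathers, with a remainder that tends to zero uniformly on the line, if and only if its unstable nonlinear Fourier modes vanish. No genericity is assumed: multiple eigenvalues, spectral singularities and infinitely many breathers are allowed. In particular, every global Schwartz solution that is bounded in the energy space resolves into solitons. For generic data, the theorem closes the transition zones left open by Charlier and Lenells.

## 1. Introduction

### 1.1 Previous results

The Boussinesq equation, written as the system $u_t=v_x$, $v_t=(u+u^2+u_{xx})_x$, is integrable [Z] but ill-posed, and its energy is indefinite. Deift [D] listed its long-time behaviour as an open problem.

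Charlier and Lenells developed its inverse scattering transform [CL1, CL2]. They proved global existence for Schwartz data under three assumptions:

- (i) the spectral function $s_{11}$ has finitely many zeros, all simple and off the jump contour;
- (ii) the scattering matrix is generic at the thresholds;
- (iii) there are no unstable modes.

Under these assumptions they proved soliton resolution, with an explicit radiation term, when $x/t$ stays away from $0$, $\pm1/\sqrt3$ and $\pm1$ [CL3, CL4]. For solitonless data, [CL1] also treats $|x\mp t|\le Ct^{1/3}$. Resolution in the remaining zones is conjectured in [CL3].

To my knowledge these are the best previous results. They do not show that the solutions stay bounded. Conditions like (i) are also standard for the focusing NLS equation [BJM]. For the Benjamin–Ono equation, whose discrete spectrum is automatically finite and simple for decaying data, see [GGM].

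### 1.2 Definitions

Replace $(x,t)$ by $(2\sqrt3\,x,4\sqrt3\,t)$, which doubles all velocities. The system becomes
$$u_t=2v_x,\qquad v_t=2(u+u^2)_x+\tfrac16u_{xxx}.\tag{1}$$
A *global solution* is a real solution $\mathbf u=(u,v)\in C^\infty([0,\infty);\mathcal S(\mathbb R))^2$. With $D=-i\partial_x$, the Lax pair is
$$\big(D^3-3D-3(uD+Du)-6v\big)f=\lambda f,\qquad -if_t=(D^2-4u)f.\tag{2}$$

Put $P(\xi)=\xi^3-3\xi$ and $\theta(\xi)=\xi x+\xi^2t$. If $\lambda=2\sin3\varphi$ with $|\operatorname{Re}\varphi|<\pi/6$, the roots of $P=\lambda$ are
$$\xi_L=\sin\varphi-\sqrt3\cos\varphi,\qquad \xi_M=-2\sin\varphi,\qquad \xi_R=\sin\varphi+\sqrt3\cos\varphi.\tag{3}$$
They are real for $\lambda\in(-2,2)$. For $\lambda\in\mathbb C_+$ we have $\xi_M\in\mathbb C_-$ and $\xi_L,\xi_R\in\mathbb C_+$, and $\operatorname{Im}(\xi_L-\xi_R)$ has the sign of $\operatorname{Re}\lambda$. A root has strictly larger imaginary part than the other two exactly when it lies in
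$$\Omega=\{\xi\in\mathbb C_+:(\operatorname{Re}\xi)^2<3+3(\operatorname{Im}\xi)^2\}.$$

Call $z\in\Omega$ a *soliton point* if $P(z)\in\mathbb R$, and put $z^\sharp=\bar z$. Call it a *breather point* if $P(z)\in\mathbb C_+$, and let $z^\sharp$ be the other root of $P=P(z)$ in $\mathbb C_+$. Define $b(z)>0$ and the velocity $c(z)$ by
$$\operatorname{Im}\big(\theta(z)-\theta(z^\sharp)\big)=b(z)\,(x-c(z)t).$$
From (3), $|c(z)|>2$.

Let $S$ be a finite set of such points. For a soliton point take $\kappa_z>0$, $\epsilon_z=1$ and $\phi_z=\sqrt{\kappa_z}\,e^{i\theta(z)}$. For a breather point take $\kappa_z\in\mathbb C\setminus\{0\}$, $\epsilon_z=0$ and $\phi_z=e^{i\theta(z^\sharp)}-\kappa_ze^{i\theta(z)}$. The *multisoliton with spectrum $S$* is
$$(U,V)=\big(-\tfrac12\mathcal E_x,-\tfrac14\mathcal E_t\big),\qquad \mathcal E=-\partial_x\log\det\Big(\epsilon_z\delta_{zz'}+\int_x^\infty\phi_z\bar\phi_{z'}\Big)_{z,z'\in S}.\tag{4}$$
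This is the classical Gram formula (see [LGZZ]). One point gives a $\operatorname{sech}^2$ soliton or a single breather, and $S=\emptyset$ gives zero. For countable $S$, we define $\mathcal E$ as the limit over finite subsets, provided it is finite. The limit is monotone by (21) below.

In Section 2 we attach two functions to the initial data.

- The function $a$ is holomorphic in $\Omega$. It is the $s_{11}$ of [CL1].
- The function $\sigma_{RL}$ is defined on $i(0,\infty)$. Up to a nonzero factor it is the $s_{12}$ of [CL1] on the segment $(0,i)$.

We say that $\mathbf u$ has *no unstable modes* if $\sigma_{RL}\equiv0$. This is assumption (iii).

Every zero $z\in\Omega$ of $a$ is a soliton or breather point. If it has multiplicity $m$, attach to it the $m$ curves
$$y_{z,e}(t)=c(z)t+\frac{e}{b(z)}\log t,\qquad e\in\{1-m,\,3-m,\dots,m-1\}.\tag{5}$$
Let $y_1,y_2,\dots$ be the distinct curves obtained, and let $S_j$ be the set of zeros that produce $y_j$. The points of $S_j$ share one velocity.

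### 1.3 Results

Let $C_0^k$ be the space of functions whose derivatives up to order $k$ are continuous and vanish at infinity.

**Theorem 1.** For every global solution the following are equivalent.

(a) There are no unstable modes.

(b) For every $K>0$,
$$\liminf_{T\to\infty}\ T^{-2}\int_0^T\!\!\int_{|x|\le KT}(u^2+u_x^2+v^2)\,dx\,dt=0.$$

(c) For each $j$ there are a set $\mathcal K_j$ of spatial profiles of multisolitons with spectrum $S_j$, compact in every $C_0^k$, and profiles $Q_j^t\in\mathcal K_j$, such that for every $k$
$$\lim_{N\to\infty}\limsup_{t\to\infty}\Big\|\mathbf u(\cdot,t)-\sum_{j\le N}Q_j^t(\cdot-y_j(t))\Big\|_{W^{k,\infty}(\mathbb R)}=0.$$

If these hold, all derivatives of $\mathbf u$ are bounded on $\mathbb R\times[0,\infty)$.

Condition (b) holds if $\mathbf u$ is bounded in $H^1\times L^2$, or even if this norm is $o(\sqrt t)$. So these solutions resolve into solitons with no spectral hypothesis at all.

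**Theorem 2.** Assume (a). Assume also that $a$ has only simple zeros in $\Omega$ and none in $[-\sqrt3,\sqrt3]$. Then there are finitely many exact multisoliton solutions $Q_j$, with spectra $S_j$, such that for every $k$
$$\Big\|\mathbf u(\cdot,t)-\sum_jQ_j(\cdot,t)\Big\|_{W^{k,\infty}(\mathbb R)}\to0\qquad(t\to\infty).$$

Theorem 2 applies to all solutions considered in [CL3] and proves the conjecture made there. We do not obtain a decay rate for the remainder, and we do not prove global existence for nongeneric data.

### 1.4 Method

We use no local parametrices. We prove an a priori bound, take limits of space-time translates, and identify the limits. Several ideas have known sources:

- that limits of translates should be reflectionless comes from Remling [R];
- the a priori bound is a quantitative form of the vanishing lemma of [DTT];
- Section 4.1 uses the triangular factorizations of [DZ] and the $\bar\partial$ extensions of [MM], but only to take weak limits;
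- Section 4.3 is suggested by Caughran's theorem [C] on singular inner factors of derivatives;
- the extremal problem in Section 4.4 is in the spirit of [PY].

Logarithmic curves like (5) are known for explicit multiple-pole solutions of NLS [S].

We use standard Hardy space theory [G], and write $N^+$ for the Smirnov class. The singular measure of a function of bounded type is local: on an interval it can be computed in any half-disc over that interval.

## 2. Direct scattering

### 2.1 Algebra

Let $E_\lambda$ be the three-dimensional solution space of (2). The vector $\vec f=(f,Df,D^2f-3uf)^T$ satisfies $\vec f_x=iA\vec f$ and $\vec f_t=iB\vec f$, where
$$A=\begin{pmatrix}0&1&0\\3u&0&1\\ \lambda+6v&3+3u&0\end{pmatrix},\qquad 
B=\begin{pmatrix}-u&0&1\\ \lambda+6v+iu_x&3+2u&0\\ u_{xx}+9u+9u^2&\lambda+6v-iu_x&3-u\end{pmatrix}.$$
Let
$$J=\begin{pmatrix}-3&0&1\\0&1&0\\1&0&0\end{pmatrix}.$$
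It has signature $(2,1)$, and $(J^{-1})_{11}=0$. The matrices $JA$ and $JB$ are Hermitian for real $\lambda$. Hence $[f,h]=\vec h^*J\vec f$ is independent of $(x,t)$ for $f\in E_\lambda$ and $h\in E_{\bar\lambda}$. Orthogonality refers to this pairing. Also
$$\partial_x(\vec f^*J\vec f)=-2\operatorname{Im}\lambda\,|f|^2.\tag{6}$$

Write $\wedge$ for the vector product in $\mathbb C^3$. Since $\operatorname{tr}A=0$ and $\operatorname{tr}B=6$, two elements $f,h\in E_{\bar\lambda}$ define $f\times h\in E_\lambda$, with vector $e^{6it}J^{-1}\overline{\vec f\wedge\vec h}$. It is orthogonal to $f$ and $h$.

Call $\alpha\in\mathbb C^3$ *negative* if $\alpha^*J\alpha<0$.

**Lemma 2.1.** Let $\alpha,\beta$ be negative, and put $\varrho=|\beta^*J\alpha|/(\alpha^*J\alpha\cdot\beta^*J\beta)^{1/2}$. Then $\varrho\ge1$ and
$$-\operatorname{Re}\frac{\alpha_1\bar\beta_1}{\beta^*J\alpha}\ge\frac{|\beta_1|^2}{2\varrho^2|\beta^*J\beta|}.$$

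*Proof.* Normalize $\alpha^*J\alpha=\beta^*J\beta=-1$ and $\beta^*J\alpha=-\varrho$. Then $\alpha=\varrho\beta+\sqrt{\varrho^2-1}\,e$ for a $J$-orthonormal basis $\beta,e,e'$. Since $(J^{-1})_{11}=0$,
$$|e_1|^2+|e_1'|^2=|\beta_1|^2.\tag{7}$$
So the left side is at least $(1-\sqrt{1-\varrho^{-2}})|\beta_1|^2$. ∎

### 2.2 Jost solutions

The following facts are standard Volterra theory and need no genericity; see [BDT] and [CL1, §3].

Put $\mathbf e(\xi)=(1,\xi,\xi^2)^T$. For $\xi\in\operatorname{cl}\Omega\cup[-2,2]$ there is a unique $f^+(\xi)\in E_{P(\xi)}$ with $e^{-i\theta(\xi)}\vec f^+\to\mathbf e(\xi)$ as $x\to+\infty$. On the conjugate set there is a unique $f^-(\xi)$ with this behaviour at $-\infty$.

Both are holomorphic in the interior and smooth up to the boundary. This includes double roots, because the Volterra kernel and its $\xi$-derivatives grow at most polynomially. For fixed $t$, as $\xi\to\infty$,
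$$e^{-i\theta}f^\pm=1+c_1^\pm\xi^{-1}+c_2^\pm\xi^{-2}+O(\xi^{-3}),$$
and this may be differentiated in $x$. Write $c_j=c_j^+$. Substitution in (2) gives
$$c_1=-2i\int_x^\infty u,\qquad Dc_2=2v+2uc_1+iu_x.\tag{8}$$

Define
$$a(\xi)=\frac{[f^+(\xi),f^-(\bar\xi)]}{P'(\xi)},\qquad \sigma_{jk}(\lambda)=[f^+(\xi_j),f^-(\bar\xi_k)]\quad(j,k\in\{L,R\},\ \lambda\in i[0,\infty)).$$
For $\xi\in\Omega$, we have $e^{-i\theta}\vec f^+(\xi)\to a(\xi)\mathbf e(\xi)$ at $-\infty$, and $e^{-i\theta}\vec f^-(\bar\xi)\to\overline{a(\xi)}\,\mathbf e(\bar\xi)$ at $+\infty$. Inserting the expansions in the pairing gives
$$a(\xi)\to1,\qquad f^+(\xi)\overline{f^-(\bar\xi)}/a(\xi)=1+O(\xi^{-2}).\tag{9}$$

For $\lambda\in(-2,2)$, each of the triples $f^\pm(\xi_j)$ is an orthogonal basis, with $[f^\pm(\xi_j),f^\pm(\xi_j)]=P'(\xi_j)$. Together with (6), this shows that $\vec f^-(\xi_M)$ and $\vec f^+(\bar\xi_M)$ are negative for all $\lambda\in\mathbb C_+\cup(-2,2)$.

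By Lemma 2.1, $a(\bar\xi_M)\neq0$ for these $\lambda$, and $|a|\ge1$ on $(-1,1)$. Moreover, for each $(x,t)$,
$$g(\lambda)=-i\,\frac{f^-(\xi_M)\overline{f^+(\bar\xi_M)}}{[f^-(\xi_M),f^+(\bar\xi_M)]}$$
is a Herglotz function.

For $\lambda\in(-2,2)$, Lemma 2.1 and (7) give
$$|f^+(\xi_j)|^2\le2|a(\xi_M)|^2|P'(\xi_j)|\operatorname{Im}g,\qquad j=L,M,R.$$
Both $|a(\xi_M)|$ and $1/|P'(\xi_j)|$ are $O((4-\lambda^2)^{-1/2})$. Expand any $f\in E_\lambda$ in the basis $f^+(\xi_j)$ and compute the coefficients at $(0,0)$. This gives
$$|f(x,t)|^2\le C(4-\lambda^2)^{-3/2}\,|\vec f(0,0)|^2\operatorname{Im}g(\lambda;x,t).\tag{10}$$
Here and below, constants do not depend on $(x,t)$.

### 2.3 The Beals–Coifman solution

For $\lambda\notin[-2,2]\cup i\mathbb R$, label the roots so that $\operatorname{Im}\xi_1>\operatorname{Im}\xi_2>\operatorname{Im}\xi_3$. Put
$$\psi(\xi_1)=f^+(\xi_1),\qquad\psi(\xi_2)=\frac{f^+(\bar\xi_3)\times f^-(\bar\xi_1)}{(\xi_1-\xi_3)\,a(\xi_1)},\qquad\psi(\xi_3)=\frac{f^-(\xi_3)}{\overline{a(\bar\xi_3)}}.\tag{11}$$
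This defines one piecewise meromorphic function $\psi(\xi)$. Let $\mu=e^{-i\theta}\psi$. Then $\mu\to1$ as $\xi\to\infty$.

Each $e^{-i\theta}\vec\psi(\xi)$ is bounded in $x$ and tends to $\mathbf e(\xi)$ at $+\infty$. Therefore
$$[\psi(\xi_j),\psi(\bar\xi_k)]=P'(\xi_j)\delta_{jk},\qquad \psi(\xi_j)\times\psi(\xi_k)=(\bar\xi_k-\bar\xi_j)\psi(\bar\xi_l),\tag{12}$$
where $j,k,l$ are distinct in the second identity. By the first identity, for space-time points $p,q$ the sum
$$\sum_j\psi(p,\xi_j)\overline{\psi(q,\bar\xi_j)}\big/P'(\xi_j)\tag{13}$$
is the $(1,3)$ entry of the transfer matrix from $q$ to $p$. So it is entire in $\lambda$, and it vanishes if $p=q$.

**From here through Section 5 we assume that there are no unstable modes.** Let
$$\Gamma=\xi_L(i[0,\infty))\cup\xi_R(-i[0,\infty)).$$

**Lemma 2.2.**

(a) The zeros of $a$ in $\operatorname{cl}\Omega$ form a compact set. It consists of breather points, finitely many simple soliton points, and a null set of real points with $1<|\xi|<\sqrt3$.

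(b) The function $\mu$ is meromorphic off $[-2,2]\cup\Gamma$. Its poles lie among the points $\bar z,z^\sharp$ with $z\in\Omega$ and $a(z)=0$. Its jump across $\Gamma$ is
$$\rho(\xi)\,e^{i\theta(-\bar\xi)-i\theta(\xi)}\mu(-\bar\xi),\tag{14}$$
with $\rho$ bounded and independent of $(x,t)$. The exponential has modulus $e^{-4t|\operatorname{Re}\xi\operatorname{Im}\xi|}$.

*Proof.* (a) The function $P'a$ is smooth, and $|a|\ge1$ on $(-1,1)$. So $P'a$ vanishes at most to first order at $\pm1$, and $|a|\ge\frac12$ near $\pm1$.

Let $\lambda\in i[0,\infty)$. The solutions $f^+(\xi_L),f^+(\xi_R)$ span $f^+(\bar\xi_M)^\perp$, and $f^-(\bar\xi_L),f^-(\bar\xi_R)$ span $f^-(\xi_M)^\perp$. Since $[f^-(\xi_M),f^+(\bar\xi_M)]\ne0$, these two planes are paired nondegenerately. Hence $\sigma_{LL}\sigma_{RR}=\det(\sigma_{jk})\neq0$, so $a\ne0$ on the two curved sides of $\Omega$. The real zeros form a null set because they are boundary zeros of a nonzero holomorphic function.

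Soliton zeros cannot accumulate at $\pm1$ or $\infty$, so they are finite in number. At such a zero, $f^+(z)$ and $f^-(\bar z)$ are mutually orthogonal. They are also isotropic, since each decays at one end. In signature $(2,1)$ they must then be proportional. The zero is simple, because real poles of the Herglotz function $g$ are simple.

(b) At a soliton zero the numerator of $\psi(\xi_2)$ vanishes, so $\psi(\xi_2)$ is regular there. This locates the poles.

On $i(0,\infty)$, $\psi(\xi_M)$ has no jump. Write $f_j=f^+(\xi_j)$. By (12), the limits of $(\psi(\xi_L),\psi(\xi_R))$ from the right and from the left are
$$\Big(f_L,\ f_R-\frac{\sigma_{RL}}{\sigma_{LL}}f_L\Big)\qquad\text{and}\qquad\Big(f_L-\frac{\sigma_{LR}}{\sigma_{RR}}f_R,\ f_R\Big).$$
Since $\sigma_{RL}=0$, only $\psi(\xi_L)$ jumps. The ratio $\sigma_{LR}/\sigma_{RR}$ is bounded by the large-$\xi$ expansions, and $\xi_R=-\bar\xi_L$ on this ray. The jump on $-i(0,\infty)$ follows by biorthogonality. ∎

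Let $z\in\operatorname{cl}\Omega$ be a zero of $a$, and put $\lambda_0=P(z)$. If $z$ is real, let $z^\sharp$ be the other one of $\xi_L,\xi_R$. Let $\Delta$ be a small disc about $\lambda_0$, replaced by its upper half if $z$ is real. On $\Delta$, let $\xi,\xi^\sharp,\xi^\flat$ be the branches of the roots with $\xi(\lambda_0)=z$ and $\xi^\sharp(\lambda_0)=z^\sharp$. Regard $a=a(\xi)$ as a function of $\lambda$, and put
$$Y=\psi(\xi),\qquad X=a\,\psi(\xi^\sharp).$$
The solutions $X,Y,\psi(\xi^\flat),\psi(\bar\xi^\flat)$ are regular on $\operatorname{cl}\Delta$.

**Lemma 2.3.** We have $X=\gamma Y+aH$, where the scalar $\gamma\ne0$ and $H\in E_\lambda$ are holomorphic in $\Delta$ and smooth up to the boundary.

*Proof.* First, $X(\lambda_0)\neq0$. This is clear at a soliton point. In the other cases, the two factors of the cross product in (11) are independent, since $f^-(\xi_M)$ is orthogonal to the second but not to the first.

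By (12), $\vec Y\wedge\vec X$ is $a$ times a regular vector. Choose a linear functional $\ell$ of the vector at $(0,0)$ with $\ell(Y)\neq0$, and put $\gamma=\ell(X)/\ell(Y)$. Then $X-\gamma Y$ is divisible by $a$, and $\gamma(\lambda_0)\neq0$. ∎

## 3. The a priori bound

We first construct a multiplier that cancels the denominators in (11). In $\operatorname{cl}\mathbb C_-$, the *bad set* consists of the points $\bar z$ with $z\in\operatorname{cl}\Omega$ and $a(z)=0$, and the denominator is $\mathsf d=\overline{a(\bar\xi)}$. In $\operatorname{cl}\mathbb C_+$, it consists of the points $z^\sharp$ for breather and real zeros, and $\mathsf d=a(\xi_1(P(\xi)))$.

In each half-plane there is a holomorphic $\varpi_0$ with $|\varpi_0|\asymp|\mathsf d|$ near the bad set and $|\varpi_0|\asymp1$ elsewhere. To see this, cover the real bad points by the bases of two thin rectangles whose other sides are free of zeros. Only finitely many zeros lie outside, and rational factors handle them. For each rectangle, take a cutoff $\phi$ equal to 1 on it and supported in a slightly larger one. Use the factor $\mathsf d^\phi e^{-h}$, where $h$ is the bounded solution of $\bar\partial h=\log\mathsf d\;\bar\partial\phi$ given by the area Cauchy transform.

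In $\mathbb C_\pm$ put
$$\varpi=(4-P^2)^2(\xi\pm i)^{-13}\varpi_0.$$
For each fixed $(x,t)$, the function $F=\varpi\mu$ is bounded and $O(1/|\xi|)$.

**Proposition 3.1.** All derivatives of $\mathbf u$ are bounded. For $t\ge t_0$ and all $x$, we have $F=F_1+F_2$ in $\mathbb C_\pm\setminus\Gamma$, where
$$\|F_1\|_{H^2}\le C,\qquad |F_2(\xi)|\le\varepsilon(t)\operatorname{dist}(\xi,\Gamma)^{-2/3},\qquad\varepsilon(t)\to0.$$

*Proof.* Let $N=N(x,t)<\infty$ be the sum of the $L^2(\mathbb R)$ norms of $F(\cdot\pm i0)$.

*Step 1: the jump on $\Gamma$.* Let $j$ be the jump of $F$ on $\Gamma$. Cauchy's formula in $\mathbb C_\pm\setminus\Gamma$ and Hölder's inequality give $F=F_1+F_2$ with
$$\|F_1\|_{H^2}\le CN,\qquad|F_2|\le C\|j\|_{3/2}\operatorname{dist}(\xi,\Gamma\cap\mathbb C_\pm)^{-2/3}.$$
For $\xi\in\Gamma\cap\mathbb C_\pm$, the point $-\bar\xi$ is at distance at least $2\sqrt3$ from $\Gamma\cap\mathbb C_\pm$, and $|\varpi(\xi)|\asymp|\varpi(-\bar\xi)|$. So (14) gives
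$$|j(\xi)|\le Ce^{-4t|\operatorname{Re}\xi\operatorname{Im}\xi|}\big(N|\operatorname{Im}\xi|^{-1/2}+\|j\|_{3/2}\big).$$
Take $L^{3/2}$ norms and use dominated convergence. We get $\|j\|_{3/2}\le\varepsilon(t)N$ for $t\ge t_0$, with $\varepsilon(t)\to0$. We next bound $N$.

*Step 2: infinity.* Fix a large $R$. For $|\xi|>R$, Cauchy's formula gives
$$\mu(\xi)=1+\int\frac{d\mathsf m(\eta)}{\xi-\eta}.\tag{15}$$
Up to constant factors, the density of $\mathsf m$ is $\mu$ on $|\eta|=R$ and is (14) on $\Gamma\cap\{|\eta|>R\}$. By Step 1, $\int|\eta|^k|d\mathsf m|\le C_kN$ for all $k$.

Expanding along the imaginary axis shows that $c_1=\int d\mathsf m$ and $c_2=\int\eta\,d\mathsf m$. For real $|\xi|\ge2R$ we get $|\mu-1-c_1/\xi|\le CN\xi^{-2}$. Since $c_1$ is purely imaginary, $|\mu|\ge1-CN\xi^{-2}$ there. Thus
$$\int_{|\xi|>2}(1-|\mu|^2)_+\,d\xi\le C(1+N).\tag{16}$$

*Step 3: a sum rule.* Let $g_0=-i/P'(\xi_M)$. By (9), $g-g_0=O(|\lambda|^{-4/3})$, so its integral over $\mathbb R+i\eta$ vanishes. Let $\eta\downarrow0$ and use Fatou's lemma on a large bounded interval. This gives $\int_{\mathbb R}\operatorname{Im}(g-g_0)\le0$.

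For real $|\lambda|>2$ away from the poles, (13) with $p=q$ gives $\operatorname{Im}g=|\mu(\xi_2)|^2/(2P'(\xi_2))$. Hence
$$\int_{-2}^2\operatorname{Im}g\,d\lambda+\frac12\int_{|\xi|>2}(|\mu|^2-1)\,d\xi\le2.\tag{17}$$

On both sides of $[-2,2]$, (11) gives $|\varpi\vec\psi(0,0)|\le C(4-\lambda^2)^{3/2}$. So (10) yields
$$\int_{-2}^2|F(\xi\pm i0)|^2d\xi\le C\int_{-2}^2\operatorname{Im}g\,d\lambda.$$
By (16) and (17),
$$N^2\le C\int_{-2}^2\operatorname{Im}g+C\int_{|\xi|>2}(|\mu|^2-1)_++C\le C(1+N).$$
Therefore $N\le C$.

*Step 4: derivatives.* Fix $n\ge1$ and $t\ge t_0$. Let $M\ge1$ be the least number such that
$$\|\partial_x^ku\|_\infty\le M^{k+2},\qquad\|\partial_x^kv\|_\infty\le M^{k+3}\qquad(k\le n).$$
Rescale $x$ by $M+|\xi|$ in the first equation of (2). Its coefficients become bounded in $C^{n-1}$, so
$$\|\partial_x^k\mu(\cdot,\xi)\|_\infty\le C(M+|\xi|)^k\|\mu(\cdot,\xi)\|_\infty\qquad(k\le n+2).$$
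The moment formulas in Step 2 now give $\|\partial_x^kc_j\|_\infty\le CM^k$ for $j=1,2$ and $k\le n+2$. By (8), $\|\partial_x^ku\|_\infty\le CM^{k+1}$ and $\|\partial_x^kv\|_\infty\le CM^{k+2}$ for $k\le n$. Minimality of $M$ forces $M\le C$. Time derivatives are then bounded by (1). ∎

For bounded $\xi$, (2) now gives $|\partial^\alpha\mu(x)|^2\le C\int_x^{x+1}|\mu|^2$. So the pointwise and local $H^2$ bounds for $\varpi\mu$ also hold for its $(x,t)$-derivatives.

## 4. Limits of translates

**Proposition 4.1.** Let $p_n=(x_n,t_n)$ with $t_n\to\infty$. Along a subsequence, $\mathbf u(p_n+\cdot)$ converges in $C^\infty_{\rm loc}(\mathbb R^2)$ to a multisoliton. Its spectrum is the set $S$ of zeros $z\in\Omega$ for which $x_n-y_{z,e}(t_n)$ is bounded along the subsequence for some $e$.

The proof occupies this section. Put $r_n=|p_n|$ and
$$\psi^n(p,\xi)=e^{-i\theta(p_n,\xi)}\psi(p_n+p,\xi).$$
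By Proposition 3.1 we may assume that $p_n/r_n\to\hat p$, that $\mathbf u(p_n+\cdot)\to(U,V)$, and that $\psi^n\to\psi^\infty=e^{i\theta}\mu^\infty$. The last convergence holds with all $p$-derivatives, locally uniformly away from $[-2,2]$, $\Gamma$ and the poles. Near the rest of $\mathbb R$ this follows from Cauchy's formula, because the bound $|\operatorname{Im}\xi|^{-1/2}$ is integrable on circles centred on $\mathbb R$.

The limit has the following properties.

- It solves (2) for $(U,V)$ and satisfies (12) and (13). The limit of $g$ is Herglotz.
- It has no jump on $\Gamma$, and $\varpi\mu^\infty(p,\cdot)\in H^2(\mathbb C_\pm)$. The boundary values of $\varpi\psi^n$ converge weakly in $L^2_{\rm loc}(\mathbb R\setminus\{\pm\sqrt3\})$.
- By (15), $\mu^\infty=1+c_1^\infty/\xi+\cdots$ is holomorphic at infinity. Here $c_1^\infty$ is purely imaginary, $\partial_xc_1^\infty=2iU$ and $\partial_tc_1^\infty=4iV$.

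Define
$$w(p,q,\xi)=\mu^\infty(p,\xi)\overline{\mu^\infty(q,\bar\xi)}.$$

### 4.1 The jump becomes scalar

**Lemma 4.2.** There is a function $d>0$ on $\mathbb R$, depending on the sequence only through $\hat p$ and equal to 1 off $[-2,2]$, such that for every $p$
$$\mu^\infty(p,\xi+i0)=d(\xi)\,\mu^\infty(p,\xi-i0)\quad\text{a.e.}$$
Moreover $w(p,p,\cdot)\in L^1_{\rm loc}(\mathbb R)$.

*Proof.* Put $\vartheta_j(\lambda)=\theta(\hat p,\xi_j(\lambda))$ for $j=L,M,R$. By (3), the differences $\vartheta_j-\vartheta_k$ have finitely many critical points. Let $I\subset(-2,2)$ be an open interval that avoids these points, $0$, and the images of the real zeros of $a$. Such intervals cover almost all of $(-2,2)$.

On $I$, the bases $\psi_j^\pm=\psi(\xi_j(\lambda\pm i0))$ are smooth in $\lambda$ and satisfy $[\psi_j^+,\psi_k^-]=P'(\xi_j)\delta_{jk}$. Both $\psi_M^\pm$ are negative. The span of $\psi_L^+,\psi_R^+$ is orthogonal to $\psi_M^-$, so it is positive definite. Thus every subfamily of the $\psi_j^+$ spans a nondegenerate space, which has a negative direction exactly when the subfamily includes $\psi_M^+$.

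We may therefore apply Gram–Schmidt in order of decreasing $\vartheta_j'$. The resulting vectors $h_j$ satisfy $[h_j,h_j]=d_jP'(\xi_j)$ with $d_j>0$. Expanding $h_j$ in both bases gives
$$\psi_j^++\sum_{\vartheta_k'>\vartheta_j'}\beta_{jk}\psi_k^+=d_j\psi_j^-+\sum_{\vartheta_k'<\vartheta_j'}\beta_{jk}\psi_k^-,$$
with smooth coefficients independent of $(x,t)$.

Evaluate at $p_n+p$, multiply by $e^{-i\theta(p_n,\xi_j)}$, and integrate against a test function. A term in the left sum becomes
$$\int\beta\,e^{i\theta(p_n,\xi_k)-i\theta(p_n,\xi_j)}\,\psi^n(p,\xi_k(\lambda+i0))\,d\lambda,\qquad\beta\in C_c^\infty(I).$$
Extend $\beta$ smoothly to a thin neighbourhood in $\mathbb C_+$ and apply Stokes' theorem. There the exponential is $O(e^{-cr_n\operatorname{Im}\lambda})$ and $\psi^n=O((\operatorname{Im}\lambda)^{-1/2})$. So the integral tends to zero. The right sum is treated in $\mathbb C_-$. This proves the first claim.

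It follows that the two boundary values of $w=w(p,p,\cdot)$ agree and are nonnegative. By (13),
$$\frac{w(\xi_L)}{P'(\xi_L)}+\frac{w(\xi_R)}{P'(\xi_R)}=\frac{w(\xi_M)}{|P'(\xi_M)|}.$$
The right side is the boundary imaginary part of a Herglotz function, so it is integrable on $(-2,2)$. Changing variables proves the second claim. ∎

### 4.2 The poles

Use the notation of Lemma 2.3. For $n\le\infty$ put $Y_n=\psi^n(\xi)$ and $X_n=a\psi^n(\xi^\sharp)$. For finite $n$,
$$X_n=\gamma_nY_n+aH_n,\qquad\gamma_n=\gamma e^{i\Theta_n},\qquad\Theta_n=\theta(p_n,\xi)-\theta(p_n,\xi^\sharp).\tag{18}$$
Let $W(f,h)=fDh-hDf$ and $\psi^\flat=\psi^\infty(\xi^\flat)$. By (12), up to holomorphic nonvanishing factors,
$$w(p,q,\xi)=\frac{Y_\infty(p)\,W(X_\infty,\psi^\flat)(q)}a,\qquad w(p,q,\xi^\sharp)=\frac{X_\infty(p)\,W(Y_\infty,\psi^\flat)(q)}a.\tag{19}$$

**Lemma 4.3.** Let $z\in\Omega$ be a zero of $a$. If $z\notin S$, then $w$ is regular at $z$ and $z^\sharp$. If $z\in S$, then $w$ has simple poles there, with residues that do not vanish identically in $(p,q)$.

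*Proof.* Let $m,k,l$ be the orders of vanishing at $\lambda_0$ of $a$ and of the solutions $X_\infty,Y_\infty$. By (12), $\vec X_\infty\wedge\vec Y_\infty$ vanishes to order exactly $m$, so $k+l\le m$.

The leading Taylor coefficients of $X_\infty$ and $Y_\infty$ are orthogonal to $\psi^\infty(\bar\xi^\flat)$, while $\psi^\flat$ is not. So each of them is independent of $\psi^\flat$. By (19), both poles have order exactly $m-k-l$.

Fix $p$ where neither leading coefficient vanishes. By Hurwitz's theorem, $X_n(p)$ and $Y_n(p)$ are convergent nonvanishing functions times monic polynomials of degrees $k$ and $l$, whose roots tend to $\lambda_0$.

Suppose $m\ge2$. Then $z$ is a breather point, and
$$\Theta_n=\pm2\sqrt3\cos\varphi\,(x_n+2t_n\sin\varphi).$$
Its critical points solve $4t_n\sin^2\varphi+x_n\sin\varphi-2t_n=0$. For every real nonzero $(x_n,t_n)$ this forces $\sin\varphi$, and hence $\lambda$, to be real. So $\Lambda_n=i\Theta_n'(\lambda_0)$ satisfies $|\Lambda_n|\asymp r_n$. If $m=1$, put $\Lambda_n=r_n$.

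In the variable $s=\Lambda_n(\lambda-\lambda_0)$, (18) becomes
$$\mathsf A_n(s)\equiv C_nE_n(s)\mathsf B_n(s)\pmod{s^m},\qquad |C_n|\asymp|\gamma_n(\lambda_0)|\,r_n^{k-l}.$$
Here $E_n\to e^s$ modulo $s^m$. The polynomials $\mathsf A_n,\mathsf B_n$ are monic of degrees $k,l$, with roots $o(r_n)$.

If $k'+l'\le m$, the map $(\mathsf A,\mathsf B)\mapsto\mathsf A-e^s\mathsf B \bmod s^m$ is injective on pairs with $\deg\mathsf A<k'$ and $\deg\mathsf B<l'$. Indeed, $\mathsf A-e^s\mathsf B$ solves a linear ODE of order $k'+l'$. For large $n$, the map with $E_n$ in place of $e^s$ is therefore uniformly bounded below. Apply this to $(\mathsf A_n,C_n\mathsf B_n)$.

- The case $k+l\le m-2$ is impossible.
- If $k+l=m-1$, either leading coefficient controls all coefficients. So $|C_n|\asymp1$.
- Suppose $k+l=m$. If $k\ge1$, the top two coefficients of $\mathsf A_n$ control all coefficients, so $C_n=o(r_n)$. Likewise $1/C_n=o(r_n)$ if $l\ge1$.

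In the second case, $|\gamma_n(\lambda_0)|\asymp r_n^{l-k}$, and $l-k$ is one of the exponents $e$ in (5). In the third case, $l-k$ has the other parity, and $|\gamma_n(\lambda_0)|r_n^{-e}$ tends to $0$ or $\infty$ for every such $e$.

Finally, $|\gamma_n(\lambda_0)|\asymp e^{-b(z)(x_n-c(z)t_n)}$. So a pole is present exactly when $b(z)(x_n-c(z)t_n)+e\log r_n$ is bounded for some $e$. We may replace $r_n$ by $t_n$ here, since either condition forces $r_n\asymp t_n$. The set of exponents is symmetric, so the condition says $z\in S$. ∎

### 4.3 Spectral singularities

Let $\mathcal B$ be the Blaschke product in $\mathbb C_+$ with simple zeros at all $z\in S$, and at $z^\sharp$ for the breather points of $S$. It converges, since its zeros are zeros of the bounded function $\varpi(\xi)\overline{\varpi(\bar\xi)}$.

**Lemma 4.4.** We have $\mathcal B\,w(p,q,\cdot)\in N^+(\mathbb C_+)$.

*Proof.* The function $\mathcal Bw$ is holomorphic and of bounded type. We must exclude a singular inner factor in its denominator. Such a factor can only be carried by the real zeros $z$ of $a$ and their partners $z^\sharp$.

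Work in a half-disc $\Delta$ at such a zero. Let $X_n,Y_n$ now denote one fixed component of $\vec X_n,\vec Y_n$ at a fixed point. Let $\tilde X_n,\tilde Y_n$ denote a second such choice. All are bounded in $H^2(\Delta)$, and the components of $\vec\psi^\flat$ lie in $H^2(\Delta)$. By (19), it suffices to show that the singular measure of $X_\infty\tilde Y_\infty$ dominates that of $a$, unless the product vanishes identically.

Put $\hat\Theta=\lim\Theta_n/r_n$. It is real on $\mathbb R$ and nonconstant.

*Case 1: $\hat\Theta'(\lambda_0)\ne0$.* Suppose the derivative is positive. After shrinking $\Delta$, the $\gamma_n$ are uniformly bounded and tend to zero pointwise. The functions $X_n-\gamma_nY_n=aH_n$ are bounded in $H^2$, are divisible by the inner factor of $a$, and converge to $X_\infty$. So that inner factor divides $X_\infty$. If the derivative is negative, divide (18) by $\gamma_n$ to see that it divides $\tilde Y_\infty$.

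*Case 2: $\hat\Theta'(\lambda_0)=0$.* The critical point is isolated. By Case 1, only an atom at $\lambda_0$ remains to be treated. Put $\zeta=\lambda-\lambda_0$ and write $a=e^{-i\tau/\zeta}a_0$, where $\tau\ge0$ and $a_0$ is bounded with no atom at $0$. With primes denoting $\lambda$-derivatives, define
$$Z_n=\frac1{r_n}\Big(X_n'\tilde Y_n-Y_n'\tilde X_n-\frac{\gamma_n'}{\gamma_n}X_n\tilde Y_n\Big).$$
Substitute (18). All terms without a factor $a$ or $a'$ cancel, so $|Z_n|\le C(n)(|a|+|a'|)$.

Let $\mathcal H\subset\Delta$ be a small disc tangent to $\mathbb R$ at $\lambda_0$. On $\mathcal H$ we have $\operatorname{Im}\zeta\ge c|\zeta|^2$, and Cauchy's estimate for $a_0$ gives $|a'|\le C|\zeta|^{-2}|e^{-i\tau/\zeta}|$. So $\zeta^4e^{i\tau/\zeta}Z_n$ is bounded on $\mathcal H$ for each $n$.

The $H^2$ bounds give $|Z_n|\le C(\operatorname{Im}\zeta)^{-2}$, uniformly in $n$. Also $|e^{i\tau/\zeta}|$ is constant on $\partial\mathcal H\setminus\{\lambda_0\}$. By the maximum principle for bounded functions, $|\zeta^4e^{i\tau/\zeta}Z_n|\le C$ on $\mathcal H$, uniformly in $n$.

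Since $Z_n\to-i\hat\Theta'X_\infty\tilde Y_\infty$, we obtain
$$\limsup_{y\downarrow0}\ y\log|X_\infty\tilde Y_\infty(\lambda_0+iy)|\le-\tau.$$
The left side is minus the mass of the atom of $X_\infty\tilde Y_\infty$ at $\lambda_0$, in the normalization where $e^{-i\tau/\zeta}$ has mass $\tau$. This is the mean type formula [dB, Theorem 10]. So that atom has mass at least $\tau$. ∎

### 4.4 Identification of the limit

*Normalization.* Let $I$ be the greatest common inner divisor of the functions $\varpi\mu^\infty(p,\cdot)$ in $\mathbb C_+$. Let $I_\varpi$ be the inner factor of $\varpi$, and let $O_d$ be outer with $|O_d|^2=d$. It exists because $d$ is the ratio of the boundary moduli of two nonzero functions of bounded type.

Put $\delta=IO_d/I_\varpi$. Each factor is holomorphic and unimodular at infinity, so we may normalize $\delta(\infty)=1$. Define
$$\nu_p=\mu^\infty(p,\xi)/\delta(\xi),\qquad\tilde\nu_p=\delta(\xi)\,\overline{\mu^\infty(p,\bar\xi)}.$$
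Then $w(p,q,\cdot)=\nu_p\tilde\nu_q$. The $\nu_p$ lie in $N^+$ and have no common inner factor. By Lemma 4.4, $\mathcal B\tilde\nu_q\in N^+$. By Lemma 4.2, $\tilde\nu_p=\bar\nu_p$ a.e. on $\mathbb R$, and $\nu_p\in L^2_{\rm loc}$. Hence
$$\nu_p-1\in H^2,\qquad\mathcal B(\tilde\nu_p-1)\in H^2.$$

*Residue relations.* Put $\Psi=e^{i\theta}\nu_p$, and let $R_\eta(p)$ be the residue of $e^{-i\theta}\tilde\nu_p$ at $\eta$. We use that (13) is entire.

At a breather point of $S$ this gives
$$\Psi(p,z)R_z(q)+\Psi(p,z^\sharp)R_{z^\sharp}(q)=0.$$
Neither term vanishes identically, by Lemma 4.3. So for a constant $\kappa_z\ne0$,
$$\Psi(z^\sharp)=\kappa_z\Psi(z),\qquad R_z=-\kappa_zR_{z^\sharp}.\tag{20a}$$

At a soliton point it gives $\Psi(p,z)R_z(q)+\overline{\Psi(q,z)R_z(p)}=0$. So for a real constant $\kappa_z\neq0$,
$$R_z=i\kappa_z\overline{\Psi(z)}.\tag{20b}$$
The limit of $g$ has residue $-\kappa_z|\Psi(z)|^2$ at $P(z)$. Since it is Herglotz, $\kappa_z>0$.

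*An extremal problem.* For $f\in\mathbb C+H^2$, define
$$\ell_z(f)=\sqrt{\kappa_z}\,e^{i\theta(z)}f(z)\qquad\text{or}\qquad\ell_z(f)=e^{i\theta(z^\sharp)}f(z^\sharp)-\kappa_ze^{i\theta(z)}f(z),$$
at soliton and breather points respectively. Put $\|h\|^2=\frac1{2\pi}\int_{\mathbb R}|h|^2$. The function $\mathcal E$ in (4) satisfies
$$\mathcal E=\min\Big\{\|h\|^2+\sum_{\rm solitons}|\ell_z(1+h)|^2:\ h\in H^2,\ \ \ell_z(1+h)=0\text{ at breather points}\Big\}.\tag{21}$$

To check this, write $h(\xi)=\int_0^\infty k(s)e^{i\xi s}ds$. Then $\|h\|=\|k\|_2$, $\ell_z(1)=\phi_z$ and $\ell_z(h)=\int_0^\infty k(s)\phi_z(x+s)\,ds$. For finite $S$, (21) is a least-norm problem whose Gram matrix $\mathsf G$ is the matrix in (4). Its value is $\phi^*\mathsf G^{-1}\phi=-\partial_x\log\det\mathsf G$. For infinite $S$, weak compactness shows that the finite minima increase to (21), provided an admissible $h$ exists.

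By (20a), $h_0=\nu_p-1$ is admissible. We claim that it is the minimizer.

Suppose $\mathcal BG\in H^1$, and the residues of $G$ at $z$ and $z^\sharp$ cancel for each breather point of $S$. Then
$$\frac1{2\pi}\int_{\mathbb R}G=i\sum_{\rm solitons}\operatorname{Res}_zG.\tag{22}$$
For finite $S$ this is the residue theorem. In general, as in Section 3, take two thin rectangles $O$ in the upper $\lambda$-plane, standing on $(-2,0)$ and $(0,2)$, that contain all but finitely many $P(z)$ and whose other sides are free of zeros. Apply the residue theorem outside the sets $\xi_L(O),\xi_R(O)$. The extra terms are
$$\oint_{\partial O}\Big(\frac{G(\xi_L)}{P'(\xi_L)}+\frac{G(\xi_R)}{P'(\xi_R)}\Big)d\lambda.$$
The integrand has no poles and no singular denominator, so it lies in $N^+(O)$. It is integrable on $\partial O$, so the integral vanishes. This proves (22).

Let $h\in H^2$ satisfy $\ell_z(h)=0$ at all breather points. By (20a), we may apply (22) to $h(\tilde\nu_p-1)$. By (20b), the result is
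$$\langle h,h_0\rangle+\sum_{\rm solitons}\ell_z(h)\overline{\ell_z(1+h_0)}=0.$$
This is the Euler–Lagrange equation of the convex problem (21). So $h_0$ is the minimizer.

Next apply (22) to $\nu_p\tilde\nu_p-1$, which is $O(\xi^{-2})$ because $c_1^\infty$ is imaginary. Write $h_0=\mathsf c/\xi+\cdots$ at infinity, so that $\mathrm{p.v.}\int h_0=-i\pi\mathsf c$. We find
$$\|h_0\|^2-\operatorname{Re}(i\mathsf c)=-\sum_{\rm solitons}|\ell_z(1+h_0)|^2.$$
Thus $\mathcal E=\operatorname{Re}(i\mathsf c)$. Since $\mathsf c-c_1^\infty$ is constant in $p$, we get $\mathcal E_x=-2U$ and $\mathcal E_t=-4V$. This proves Proposition 4.1. ∎

## 5. Resolution

**Proof of (a) ⇒ (c).** Proposition 4.1 has the following consequence.

(∗) If $t_n\to\infty$ and $|x_n-y_j(t_n)|\to\infty$ for every $j$, then $\mathbf u(p_n+\cdot)\to0$ in $C^\infty_{\rm loc}$.

Let $\mathcal K_j$ be the set of $C^\infty_{\rm loc}$ limit points of $\mathbf u(y_j(t)+\cdot,t)$ as $t\to\infty$. It is compact in $C^\infty_{\rm loc}$. By Proposition 4.1 it consists of profiles of multisolitons with spectrum $S_j$.

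These profiles decay uniformly at infinity, with all derivatives. Otherwise we could find $t_n\to\infty$ and $|s_n|\to\infty$, with $s_n=o(\log t_n)$, such that some derivative of $\mathbf u$ stays away from zero at $(y_j(t_n)+s_n,t_n)$. Distinct curves separate at least logarithmically, so this contradicts (∗). Hence $\mathcal K_j$ is compact in every $C_0^k$.

Choose $Q_j^t\in\mathcal K_j$ nearest to $\mathbf u(y_j(t)+\cdot,t)$ in a metric for $C^\infty_{\rm loc}$. The remainder after subtracting $N$ terms then tends to zero at bounded distance from $y_1,\dots,y_N$.

Suppose its $W^{k,\infty}$ norm has upper limit greater than $\varepsilon$ for arbitrarily large $N$. For each such $N$, some derivative of $\mathbf u$ of order at most $k$ exceeds $c\varepsilon$ at points that are arbitrarily late and arbitrarily far from $y_1,\dots,y_N$. A diagonal sequence contradicts (∗). ∎

**Proof of (c) ⇒ (b).** Fix $\varepsilon>0$. By (c), for large $t$ the density $u^2+u_x^2+v^2$ is bounded, and it is at most $\varepsilon$ outside a set of bounded measure. This gives (b). ∎

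**Proof of Theorem 2.** Now $a$ has finitely many zeros, and each curve is a line $y_j(t)=ct$. Take $p_n=(ct_n,t_n)$ in Section 4. We claim that $\delta$ depends only on $c$.

- Its boundary modulus is $\sqrt d$, which depends only on $c$.
- It has no singular factor. Indeed $\nu_p$ and $\tilde\nu_p$ are rational, because $\mathcal B$ is finite. Since $\varpi$ has no singular factor, neither $\delta=\mu^\infty/\nu_p$ nor $1/\delta=\overline{\mu^\infty(\bar\xi)}/\tilde\nu_p$ has a singular denominator.
- Its order at a point of $\mathbb C_+$ is that of the solution $\psi^\infty$. By (12), this order is zero except at the points $z,z^\sharp$. There it is determined by the pair $(k,l)$ of Lemma 4.3. By (18), this pair is $(0,0)$, $(1,0)$ or $(0,1)$ according as $c(z)=c$, $c(z)<c$ or $c(z)>c$.

Together with $\delta(\infty)=1$, these facts determine $\delta$.

For $z\in S_j$, (18) gives $X_\infty=(\lim\gamma_n)Y_\infty$ at $\lambda_0$. By (20a) and (20b), it follows that
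$$\kappa_z=\kappa_z^*\lim e^{i\Theta_n(\lambda_0)},$$
with $\kappa_z^*$ independent of the sequence. Let $Q_j$ be the multisoliton with constants $\kappa_z^*$. By (4), its translate by $p_n$ has constants $\kappa_z^*e^{i\Theta_n(\lambda_0)}$. Hence $\mathbf u-Q_j\to0$ locally around $x=ct$.

As $t$ varies, the phases $e^{i\Theta}$ along $x=ct$ follow a linear flow on a torus. This flow is recurrent, so every $Q_j(ct+\cdot,t)$ lies in $\mathcal K_j$. We may therefore take it as $Q_j^t$ in the proof above. ∎

## 6. Unstable modes prevent resolution

We prove (b) ⇒ (a). Put $\mathsf e=u^2+u_x^2+v^2$. By a diagonal argument and the choice of a good time slice, (b) gives a sequence $T\to\infty$ such that
$$\int_0^T\!\!\int_{|x|\le KT}\mathsf e=o(T^2)\ \text{ for every }K,\qquad\int_{|x|\le T}\mathsf e(x,T)\,dx=o(T).$$
All asymptotics below are along this sequence.

**Lemma 6.1.** Fix $K\in\mathbb R$ and a compact set of $\lambda$ avoiding $\pm2$. Uniformly for these $\lambda$ and $f\in E_\lambda$,
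$$|\vec f(0,T)|\le e^{\Lambda T+o(T)}|\vec f(KT,0)|,\qquad\Lambda=\max_j\operatorname{Im}(K\xi_j-\xi_j^2).$$

*Proof.* Use the norm in which the $\mathbf e(\xi_j)$ are orthonormal. Put $\mathsf L=\log|\vec f|$ and $\mathsf n=\vec f/|\vec f|$. Then
$$|\mathsf L_x|+|\mathsf n_x|\le C(1+|u|+|v|).$$
Along the line $x=x_0+K(T-t)$,
$$\frac{d\mathsf L}{dt}\le\Lambda+C(\sqrt{\mathsf e}+\mathsf e)+u_{xx}\,\mathsf q(\mathsf n),$$
where $\mathsf q$ is a real quadratic form with bounded coefficients.

Integrate in $t$, and average in $x_0$ against a smooth bump of mass one and width $\eta T$. Integrate the $u_{xx}$ term by parts in $x_0$. The total error is at most
$$C_\eta T^{-1}\int_0^T\!\!\int_{|x|\le(|K|+1)T}(\sqrt{\mathsf e}+\mathsf e)=o(T).$$
Replacing the averages at $t=0$ and $t=T$ by the values at $x_0=0$ costs $C\eta T+o(T)$. Let $\eta\to0$. ∎

Suppose $\sigma_{RL}(\lambda_0)\ne0$ at some $\lambda_0\in i(0,\infty)$. On a small disc $\Delta$ about $\lambda_0$, the rates $\alpha_j=-\operatorname{Im}\xi_j^2$ satisfy $\alpha_R+2c\le\alpha_M<\alpha_L$ for some $c>0$. Their sum is zero.

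Let $\Phi(\lambda)$ be the transfer matrix from $(0,0)$ to $(0,T)$. It is entire, $|\det\Phi|=1$, and $\Phi(\lambda)^{-1}=J^{-1}\Phi(\bar\lambda)^*J$. Lemma 6.1 with $K=0$ gives, on $\Delta$,
$$\|\Phi\|\le e^{\alpha_LT+o(T)},\qquad\|\Phi^{-1}\|\le e^{-\alpha_RT+o(T)}.\tag{23}$$

On the two halves of $\Delta$, define
$$f=f^+(\xi_R)\quad(\operatorname{Re}\lambda<0),\qquad f=f^+(\bar\xi_M)\times f^-(\bar\xi_L)\quad(\operatorname{Re}\lambda>0).$$
Both pieces extend continuously to the imaginary axis. They are nonzero there, because $f^-(\xi_M)$ is orthogonal to $f^-(\bar\xi_L)$ but not to $f^+(\bar\xi_M)$. They are linearly independent at $\lambda_0$, because the second is orthogonal to $f^-(\bar\xi_L)$ and the first is not.

Apply Lemma 6.1 to each $f^+$ with $K$ large and positive, and to $f^-$ with $K$ large and negative. In each case the maximum defining $\Lambda$ is attained at the root of that Jost solution. So, locally uniformly on $\Delta\setminus i\mathbb R$,
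$$|\vec f(0,T)|\le e^{\alpha_RT+o(T)}.\tag{24}$$

Fix $\lambda_1\in\Delta\setminus i\mathbb R$. Let $\mathsf v$ be the unit vector parallel to $\vec f(0,T;\lambda_1)$, and put
$$h(\lambda)=e^{i\xi_R^2T}\Phi(\lambda)^{-1}\mathsf v.$$
This function is holomorphic on all of $\Delta$, and $|h|\le e^{o(T)}$ by (23). At $\lambda_1$ it is parallel to $\vec f(0,0)$, and $|h(\lambda_1)|\ge e^{-o(T)}$ by (24). Also $\|\wedge^2\Phi^{-1}\|=\|\Phi\|$. Hence, on compact subsets of $\Delta\setminus i\mathbb R$ and for large $T$,
$$|h\wedge\vec f(0,0)|\le e^{(2\alpha_R+\alpha_L)T+o(T)}\le e^{-cT}.$$

Use the coordinate $\zeta=-i(\lambda-\lambda_0)$, which is real on the axis. Choose linear functionals $\ell_0,\ell_1$ such that $\ell_0$ equals 1 on both limits of $\vec f(0,0)$ at $\lambda_0$, while $\ell_1$ equals 1 on one and 0 on the other. We may take $\Delta=\{|\zeta|<2r\}$ so small from the start that
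$$F=\ell_1(\vec f(0,0))/\ell_0(\vec f(0,0))$$
is bounded, its denominator is bounded below, and its jump $j$ satisfies $\operatorname{Re}j\ge\frac12$.

Put $h_0=\ell_0(h)$ and $h_1=\ell_1(h)$. Then $|h_0F-h_1|\le Ce^{-cT}$ on compact sets off the axis. With $\epsilon=c/(2r^2)$, Cauchy's theorem in the two half-discs gives
$$\int_{-r}^r|h_0|^2\,j\,e^{-\epsilon T\zeta^2}d\zeta=\pm\oint_{|\zeta|=r}(h_0F-h_1)\,\overline{h_0(\bar\zeta)}\,e^{-\epsilon T\zeta^2}d\zeta.$$
Where $\operatorname{Re}\zeta^2\ge r^2/2$, the integrand on the right is at most $e^{-cT/4+o(T)}$. On the rest of the circle it is at most $e^{-cT/2+o(T)}$. Taking real parts, we get
$$\int_{-r/2}^{r/2}|h_0|^2\le e^{-cT/8+o(T)}.$$
Since $|h_0'|\le e^{o(T)}$ on this segment, $h_0$ is uniformly exponentially small there.

But $|h_0|\le e^{o(T)}$ on $\Delta$, and $|h_0(\lambda_1)|\ge e^{-o(T)}$. This contradicts the two-constants theorem in the slit disc. Hence $\sigma_{RL}\equiv0$, and Theorem 1 is proved. ∎
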